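\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\tX}{\widetilde X}
\newcommand{\ddb}{i\partial\overline\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\labelenumi{\rm(\roman{enumi})}

\begin{document}

\title[Plurigenera and large fundamental groups]{Plurigenera of varieties with generically large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The plurigenera of a variety of general type with generically large fundamental group increase strictly from the second one on. In particular the tricanonical system always moves, whereas Koll\'ar's theorem gives this for $|mK_X|$ only when $m\geq 4$. More precisely, the numbers $P_m$ and $\vol(mK_X)/n!$ interlace, in every dimension $n$. As a consequence, the fourth plurigenus alone bounds these varieties birationally, dimension included. No residual finiteness is assumed.
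\end{abstract}

\maketitle

\section{Introduction}

Write $P_m=h^0(X,mK_X)$ and $\vol(X)=\limsup n!\,P_m/m^n$. Our result is the following.

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective variety of general type, of dimension $n\geq 1$, with generically large fundamental group\footnote{This means that a point of the universal cover lying over a very general point of $X$ belongs to no compact irreducible analytic subset of positive dimension, see \cite{Cam,Kol95}. The condition is birationally invariant. It holds if the algebraic fundamental group is generically large.}. Then
\[
\frac{\vol(X)}{n!}\ \leq\ P_2\ <\ \frac{2^n\vol(X)}{n!}\ \leq\ P_3\ <\ \frac{3^n\vol(X)}{n!}\ \leq\ P_4\ <\ \cdots
\]
In particular $P_3\geq 2$.
\end{theorem}

Koll\'ar proved that $P_m\geq 1$ for $m\geq 2$ and that $P_m\geq 2$ for $m\geq 4$, when the algebraic fundamental group is generically large (\cite{Kol93}, \cite[Chapter 16]{Kol95}). The underlying non-vanishing theorem was extended to the topological fundamental group by Takayama \cite{Tak99,Tak03}; see also \cite{Eys}. These results leave open whether $|3K_X|$ and $|2K_X|$ move. To our knowledge the bound $m\geq 4$ has not been lowered in this generality. Theorem \ref{main} settles the question for $|3K_X|$. It does not settle it for $|2K_X|$: it only confines the possible exceptions to a bounded family in each dimension.

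More is known for varieties of maximal Albanese dimension. There $P_2\geq 2$ follows from \cite{CH}, and the inequality $n!\,P_m\leq \vol(mK_X)$ is of the Clifford--Severi type studied in \cite{Bar}. These results depend on $\mathrm{Pic}^0$ and on isogenies, which have no counterpart for a general group.

Theorem \ref{main} also gives bounds which improve with the dimension. They are derived in \S\ref{seccor}.

\begin{corollary}\label{cor}
For $X$ as in theorem \ref{main}:
\begin{enumerate}
\item $\vol(X)>n!/2^n$, and $P_{m+1}>(m/2)^n$ for every $m\geq 1$.
\item Given $c$, those $X$ with $P_4\leq c$, of all dimensions, form a birationally bounded family. So do those of given dimension with $P_2\leq c$.
\end{enumerate}
\end{corollary}

For arbitrary varieties of general type the situation is the opposite one: the volume can be doubly exponentially small in $n$, and arbitrarily many plurigenera can vanish \cite{ETW}. Taking products of such varieties with a curve of genus $2$ shows that an infinite fundamental group would not suffice in theorem \ref{main}.

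The proof counts $L^2$ sections on the universal cover through their leading monomials, as in the theory of Okounkov bodies (\cite{LM}, and \cite{Tru} for several points). On finite covers one would work at a single point with large Seshadri constant, as in \cite{Kol93,DD}. But there may be no finite cover, and a single point of the universal cover is invisible to the von Neumann dimension. We work instead along a sparse random subset of an orbit, whose law is invariant.

\section{Proof of theorem \ref{main}}\label{secmain}

Let $\pi:\tX\to X$ be the universal cover of a smooth projective variety of dimension $n\geq 1$, and $\Gamma$ its group. We fix a K\"ahler form $\omega$ on $X$ and smooth hermitian metrics on the line bundles which occur, and pull them back to $\tX$. For a line bundle $F$ on $X$, let $\cH(F)$ be the Hilbert space of $L^2$ holomorphic sections of $\pi^*F$. By Cauchy's inequalities such a section is bounded and tends to $0$ at infinity, and its jets of given order along an orbit are square summable. If $(s_i)$ is an orthonormal basis of $\cH(F)$, then $B_F=\sum|s_i|^2$ is continuous and $\Gamma$-invariant. The von Neumann dimension of $\cH(F)$ is
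\[
h_{(2)}(F)=\int_XB_F<\infty .
\]

The argument has two parts. The main one is the pair of estimates below, proved in \S\ref{secrandom}.

\begin{theorem}\label{L2}
Assume that $X$ has generically large fundamental group.
\begin{enumerate}
\item Let $F$, $L$ be line bundles and $k\geq 1$ an integer such that $kL-F$ is big. Then $h_{(2)}(F)\leq k^n\,h_{(2)}(K_X+L)$.
\item Let $M=K_X+L$ with $L$ big, and assume that $v=\limsup_k h_{(2)}(kM)/k^n$ is finite. Then $h_{(2)}(M)\leq v$. If equality holds, then $h_{(2)}(kM)\geq k^nv$ for every $k\geq1$.
\end{enumerate}
\end{theorem}

The other part, which we treat first, is the return from $\tX$ to $X$. Let $X$ be of general type, and let $Y$ be its canonical model \cite{BCHM}. After a birational modification of $X$, there is a morphism $\mu:X\to Y$ with
\[
K_X=N+E,\qquad N=\mu^*K_Y ,
\]
where $N$ is nef and big, and $E$ is an effective exceptional $\Q$-divisor with simple normal crossing support. Every member of $|rK_X|$ contains $rE$, and $\vol(X)=N^n=K_X\cdot N^{n-1}$. Since $Y$ has rational singularities, Serre vanishing and Riemann--Roch give, for $r$ large and divisible,
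\begin{equation}\label{RR}
P_r=\chi(X,rN)=\frac{\vol(X)}{n!}\Big(r^n-\frac n2\,r^{n-1}\Big)+O(r^{n-2})<\frac{r^n\vol(X)}{n!}.
\end{equation}

The next statement is essentially known (compare \cite[Chapter 15]{Kol95}). We include a proof.

\begin{proposition}\label{index}
With $X$ as above, $h_{(2)}(mK_X)=P_m$ for every $m\geq 2$.
\end{proposition}

\begin{proof}
Put $E_m=\lfloor (m-1)E\rfloor$ and
\[
G=mK_X-E_m=K_X+(m-1)N+\{(m-1)E\}.
\]
By the Kawamata--Viehweg theorem, $H^q(X,G)=0$ for $q>0$. By its $L^2$ version \cite[\S 4]{CD}, the $L^2$ cohomology of $\pi^*G$ also vanishes in positive degrees. Atiyah's theorem \cite{Ati} equates the two Euler characteristics, so that
\[
h_{(2)}(G)=h^0(X,G)=P_m .
\]
Division by a fixed holomorphic function is a bounded operation once the domain is shrunk. Hence an $L^2$ section which is divisible by the pull-back of a section on $X$ has an $L^2$ quotient. It therefore suffices to show that every non-zero $s\in\cH(mK_X)$ vanishes along $\pi^*E_m$.

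Let $D$ be a component of $E$, with coefficient $e$ and equation $\sigma_D$. Let $a$ be the least order of $s$ along the components of $\pi^{-1}(D)$. Then $s'=s/\pi^*\sigma_D^a$ belongs to $\cH(mK_X-aD)$, and $s'(y)\neq0$ for some $y\in\pi^{-1}(D)$. We use Poincar\'e series as in \cite{Gro} and \cite[\S 2]{BC}. The family $(s'(\gamma y)^2)_{\gamma\in\Gamma}$ is summable and non-zero, so its power sums do not all vanish \cite[3.2.A]{Gro}. Thus, for some $j\geq1$, the convergent series $\sum_\gamma\gamma^*(s')^{2j}$ defines a section of $2j(mK_X-aD)$ on $X$ which is non-zero at $\pi(y)$. So $|2jmK_X|$ has a member of multiplicity $2ja$ along $D$. This forces $a\geq me$, which is more than we need.
\end{proof}

We can now deduce theorem \ref{main}. Let $m\geq1$ and $r\geq 2$. Apply theorem \ref{L2}(i) with $L=mK_X$, $F=rK_X$ and $k=\lfloor r/m\rfloor+1$. By proposition \ref{index},
\[
P_r\leq (r/m+1)^n\,P_{m+1}.
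\]
Letting $r$ tend to infinity gives $m^n\vol(X)/n!\leq P_{m+1}$.

Next let $m\geq2$, and apply theorem \ref{L2}(ii) to $M=mK_X$. Here $v=m^n\vol(X)/n!$, so $P_m\leq m^n\vol(X)/n!$. Equality would give $P_{km}\geq (km)^n\vol(X)/n!$ for all $k$, contradicting \eqref{RR}. Finally $0<P_2<P_3$, hence $P_3\geq 2$. \qed

\section{Leading monomials along a random set}\label{secrandom}

This section proves theorem \ref{L2}. The group $\Gamma$ is now infinite. We fix $x\in\tX$ over a very general point of $X$, and coordinates $z=(z_1,\dots,z_n)$ centred at $x$, which we transport to all the points $\gamma x$. Near these points, line bundles are trivialised by frames coming from $X$, compatibly with tensor products.

We first need logarithmic poles at $x$ which cost little curvature and have compact support. This is a form of the local positivity used in \cite{Tak99,Tak03,Eys}.

\begin{lemma}\label{pole}
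For every $\eta>0$ there is a compactly supported function $\psi$ on $\tX$, continuous outside $x$, such that $\ddb\psi\geq-\eta\,\omega$, and $\psi\leq\log|z|^2+O(1)$ near $x$.
\end{lemma}

\begin{proof}
Choose a line bundle $H$ with positive curvature form $\Theta$, so positive that $\cH(H)$ has no base point. This is possible by H\"ormander's estimates. The invariant function $B_H$ then has a positive lower bound.

The subspace $V_q\subset\cH(H)$ of sections vanishing to order at least $q\geq 1$ at $x$ has finite codimension. Its Bergman function is thus $B_H$ minus a finite sum of terms $|s|^2$, each tending to $0$ at infinity. So the base locus of $V_q$ is a compact analytic set. By the choice of $x$, the point $x$ is isolated in it.

Take a closed ball $U$ around $x$ and $s_1,\dots,s_l\in V_q$ having $x$ as their only common zero in $U$. The function $u=\log\sum|s_i|^2$ satisfies $\ddb u\geq-\Theta$ and tends to $-\infty$ at infinity. Choose $c$ with $u+c>0$ on $\partial U$. Set $\psi=(u+c)/q$ on $U$ and $\psi=\max(u+c,0)/q$ elsewhere. Then $\ddb\psi\geq-\Theta/q$, and any large $q$ will do.
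\end{proof}

Given $\eta$ and $\psi$, let $S\subset\Gamma$ be the finite symmetric set of those $\gamma$ for which the support of $\psi$ meets its translate by $\gamma$. Let $(\xi_\gamma)_{\gamma\in\Gamma}$ be independent random variables, uniform in $[0,1]$. Consider Mat\'ern's hard-core set
\[
\Lambda=\{\gamma\in\Gamma:\ \xi_\gamma<\xi_{\gamma\gamma'}\ \text{ for all }\gamma'\in S\setminus\{1\}\}.
\]
Its law is invariant under left translations. It is almost surely non-empty, because $\Gamma$ is infinite. The functions $\psi\circ\gamma^{-1}$, $\gamma\in\Lambda$, have disjoint supports. Their sum $\Psi$ is therefore bounded above, continuous outside $\Lambda x$, and satisfies
\begin{equation}\label{Psi}
\ddb\Psi\geq-\eta\,\omega,\qquad \Psi\leq\log|z|^2+O(1)\ \text{ near each point of }\Lambda x.
\end{equation}

Order $\N^n$ by the degree $|\alpha|=\sum\alpha_i$, and lexicographically in each degree. The \emph{leading exponent} of a non-zero germ is the smallest exponent in its Taylor series. For $s\in\cH(F)$, let $c_\alpha(s)\in\ell^2(\Gamma)$ be the family whose entry at $\gamma$ is the coefficient of $z^\alpha$ in $s$ at $\gamma x$ if $\gamma\in\Lambda$, and is $0$ otherwise. Put
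\[
\cH_\alpha(F)=\bigcap_{\beta<\alpha}\ker c_\beta,\qquad
U_\alpha(F)=\overline{c_\alpha(\cH_\alpha(F))}\subset\ell^2(\Gamma).
\]
Let $(\delta_\gamma)$ be the standard basis of $\ell^2(\Gamma)$, and $\delta=\delta_1$. We define two random variables with values in $[0,1]$:
\[
d_\alpha(F)=\mathrm{dist}\big(\delta,U_\alpha(F)\big),\qquad p_\alpha(F)=1-d_\alpha(F)^2 .
\]
Thus $p_\alpha(F)$ is the squared norm of the projection of $\delta$ onto $U_\alpha(F)$. It is positive if and only if $1\in\Lambda$ and some element of $\cH_\alpha(F)$ has leading exponent $\alpha$ at $x$. Expectation is denoted by $\E$.

The following count is analogous to the use of invariant labellings in \cite{BSV}.

\begin{lemma}\label{count}
For every line bundle $F$, we have $h_{(2)}(F)=\E\sum_\alpha p_\alpha(F)$.
\end{lemma}

\begin{proof}
Let $\alpha^+$ be the successor of $\alpha$. If $\Lambda\neq\emptyset$, the $\cH_\alpha(F)$ have zero intersection, so $\cH(F)$ is the orthogonal sum of the spaces $\cH_\alpha(F)\ominus\cH_{\alpha^+}(F)$. The polar decomposition of $c_\alpha$ on $\cH_\alpha(F)$ gives a partial isometry $W_\alpha:\cH(F)\to\ell^2(\Gamma)$, with initial space $\cH_\alpha(F)\ominus\cH_{\alpha^+}(F)$ and final space $U_\alpha(F)$. It depends measurably and equivariantly on $\Lambda$. We have
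\[
B_F=\sum_\alpha\sum_\gamma|W_\alpha^*\delta_\gamma|^2 .
\]
Let $\mathcal D\subset\tX$ be a fundamental domain. By invariance of the law of $\Lambda$,
\[
\sum_\gamma\E\int_{\mathcal D}|W_\alpha^*\delta_\gamma|^2
=\sum_\gamma\E\int_{\gamma^{-1}\mathcal D}|W_\alpha^*\delta|^2
=\E\,\|W_\alpha^*\delta\|^2=\E\,p_\alpha(F).
\]
Summing over $\alpha$ gives the result.
\end{proof}

\begin{lemma}\label{product}
Let $F$, $G$ be line bundles and $\alpha,\beta\in\N^n$.
\begin{enumerate}
\item $d_{\alpha+\beta}(F+G)\leq d_\alpha(F)+d_\beta(G)$.
\item If $p_\alpha(F)>0$ and $p_\beta(G)=1$, then $p_{\alpha+\beta}(F+G)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Our sections are bounded, and the order is compatible with addition. So if $s\in\cH_\alpha(F)$ and $t\in\cH_\beta(G)$, then $st\in\cH_{\alpha+\beta}(F+G)$, and $c_{\alpha+\beta}(st)$ is the pointwise product of $c_\alpha(s)$ and $c_\beta(t)$. By continuity, $U_\alpha(F)\cdot U_\beta(G)\subset U_{\alpha+\beta}(F+G)$.

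Let $a$ and $b$ be the projections of $\delta$ onto $U_\alpha(F)$ and $U_\beta(G)$. Then (i) follows from $ab-\delta=a(b-\delta)+(a-\delta)\delta$ and $\|a\|_\infty\leq 1$. In case (ii) we have $b=\delta$ and $ab=p_\alpha(F)\,\delta$.
\end{proof}

The next two lemmas produce sections of adjoint bundles with prescribed leading exponent. The first is local. It rests on degeneration to the leading monomial, a device applied to singularities of ideals in \cite{dFEM}. For related results on jets of adjoint bundles, see \cite{KL}.

\begin{lemma}\label{local}
Let $f$ be a holomorphic germ with leading exponent $u$, let $k\geq1$, and let $\alpha=(\lfloor u_i/k\rfloor)_i$. There is a germ $g$ with leading exponent $\alpha$ such that $|g|^2|f|^{-2/k}$ is integrable near $0$.
\end{lemma}

\begin{proof}
Take an integer $T>|u|+1$ and put $w_i=T^n+T^{n-i}$. For $|\beta|<T$, the digits of $w\cdot\beta$ in base $T$ are $|\beta|,\beta_1,\dots,\beta_n$, while $w\cdot\beta\geq T^{n+1}$ otherwise. So any $\beta\in\N^n$ compares with $u$, and with $\alpha$, exactly as $w\cdot\beta$ compares with $w\cdot u$, and with $w\cdot\alpha$.

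Write $t^wz=(t^{w_1}z_1,\dots,t^{w_n}z_n)$. The function
\[
\Phi(z,t)=t^{-w\cdot u}f(t^wz)
\]
is holomorphic on the product of a small polydisc with $\{|t|<1\}$, and $\Phi(z,0)$ is a non-zero multiple of $z^u$. Since $\alpha_i-u_i/k>-1$, the function $|z^\alpha|^2|\Phi(z,0)|^{-2/k}$ is integrable. The Ohsawa--Takegoshi theorem \cite{OT}, with the plurisubharmonic weight $\frac2k\log|\Phi|$, gives a holomorphic function $G$ on this product such that
\[
G(z,0)=z^\alpha,\qquad\int|G|^2|\Phi|^{-2/k}<\infty .
\]
The circle action $\theta\cdot(z,t)=(\theta^wz,\theta^{-1}t)$ preserves $|\Phi|$ and the Lebesgue measure. So both properties persist if we replace $G$ by the average of $\theta^{-w\cdot\alpha}G(\theta\cdot(z,t))$. Then
\[
G(z,t)=\sum_{w\cdot\beta\geq w\cdot\alpha}a_\beta\, z^\beta\, t^{\,w\cdot\beta-w\cdot\alpha},\qquad a_\alpha=1 .
\]
By Fubini's theorem, there is $t\neq 0$ such that $|G(\cdot,t)|^2|\Phi(\cdot,t)|^{-2/k}$ is integrable. The germ $g(z)=G(t^{-w}z,t)$ has the required properties.
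\end{proof}

\begin{lemma}\label{global}
Assume that $kL-F$ is big, and let $b\geq0$. For $x$ very general and $\eta$ small enough, the following holds whenever $1\in\Lambda$. Let $f\neq0$ be a bounded holomorphic section of $\pi^*F$, vanishing to order at least $r$ at every point of $\Lambda x$. Let $g$ be a germ at $x$ with $|g|^2|f|^{-2/k}$ integrable. Then there is $s\in\cH(K_X+L)$ such that $s-g$ vanishes to order $>r/k+b$ at $x$, and $s$ vanishes to order $>r/k+b$ at the other points of $\Lambda x$.
\end{lemma}

\begin{proof}
Write $L-F/k\sim_\Q A+D$, with $A$ an ample and $D$ an effective $\Q$-divisor. This gives a singular metric $h_0$ on $L-F/k$, with curvature at least $2c\,\omega$ for some $c>0$, which is smooth outside $D$ and dominates a smooth metric. We require $\pi(x)\notin D$ and $(n+b)\eta\leq c$. Let $h_F$ be the smooth metric on $F$, and endow $\pi^*L$ with
\[
h=h_0\cdot h_F^{1/k}\,|f|_{h_F}^{-2/k}\cdot e^{-(n+b)\Psi}.
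\]
By \eqref{Psi} its curvature is at least $c\,\omega$. Since $|f|$ and $\Psi$ are bounded above, $h$ dominates the pull-back of a smooth metric on $L$.

View $g$ as a local section of $\pi^*(K_X+L)$. Let $\chi$ be a cut-off function equal to $1$ near $x$, with very small support. The form $g\,\overline\partial\chi$ is square integrable for $h$, because $\Psi$ is bounded on its support. Let $X^\circ\subset X$ be a non-empty affine open set. Its covering $\pi^{-1}(X^\circ)$ is Stein. H\"ormander's theorem for $(n,1)$-forms and singular metrics \cite[Chapter 5]{Dem} gives there a solution of $\overline\partial \tau=g\,\overline\partial\chi$ with $\int|\tau|_h^2<\infty$.

The section $s=\chi g-\tau$ is holomorphic and $L^2$ for the smooth metric, so it extends to an element of $\cH(K_X+L)$. Near a point of $\Lambda x$, the section $\tau$ is then holomorphic, and $|\tau|^2|z|^{-2(r/k+n+b)}$ is integrable. Hence $\tau$ vanishes there to order $>r/k+b$.
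\end{proof}

\begin{proof}[Proof of theorem \ref{L2}(i)]
Choose $x$ and $\eta$ as in lemma \ref{global}, with $b=0$. Suppose that $p_u(F)>0$. Then $1\in\Lambda$, and some $f\in\cH_u(F)$ has leading exponent $u$ at $x$. This section vanishes to order at least $|u|$ on $\Lambda x$.

Let $\alpha$ and $g$ be given by lemma \ref{local}, and let $s$ be given by lemma \ref{global} with $r=|u|$. Since $|u|/k\geq|\alpha|$, the section $s$ lies in $\cH_\alpha(K_X+L)$, and $c_\alpha(s)$ is a non-zero multiple of $\delta$. Thus $p_\alpha(K_X+L)=1$.

Each $\alpha$ arises from at most $k^n$ exponents $u$. Therefore
\[
\sum_up_u(F)\leq k^n\sum_\alpha p_\alpha(K_X+L).
\]
Taking expectations and using lemma \ref{count} gives the result.
\end{proof}

\begin{proof}[Proof of theorem \ref{L2}(ii)]
Fix an integer $b\geq1$ and put $\varepsilon=(1+2n/b)^n-1$. Apply lemma \ref{global} with $F$ trivial, $k=1$, $f=1$, $r=0$ and $g=z^\alpha$. For $\eta$ small we get
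\begin{equation}\label{jets}
p_\alpha(M)=1\quad\text{ whenever } 1\in\Lambda\text{ and }|\alpha|\leq b .
\end{equation}
Let $\mathcal A=\{\alpha:p_\alpha(M)>0\}$, and let $C$ be its convex hull. Both are empty if $1\notin\Lambda$.

Let $\mathcal A_k$ be the set of sums of $k$ elements of $\mathcal A$. By \eqref{jets} for $\alpha=0$ and lemma \ref{product}(ii), we have $p_\beta((k+1)M)=1$ for all $\beta\in\mathcal A_k$. Lemma \ref{count} gives
\[
\E\,\#\mathcal A_k\leq h_{(2)}((k+1)M).
\]
By Khovanskii's theorem \cite{Kho}, if a finite subset of $\Z^n$ contains $0$ and the standard basis, then the number of its $k$-fold sums, divided by $k^n$, tends to the Lebesgue measure of its convex hull. Applied to the finite subsets of $\mathcal A$, this gives $\Leb(C)\leq\liminf\#\mathcal A_k/k^n$. By Fatou's lemma,
\[
\E\,\Leb(C)\leq v .
\]

If $1\in\Lambda$, then by \eqref{jets} the cube $Q=[0,1]^n$ is contained in $(n/b)C$. Put $C'=(1+n/b)C$. By convexity,
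\[
C+Q\subset C',\qquad C'+Q\subset(1+2n/b)C .
\]
The second inclusion gives $\#(C'\cap\Z^n)\leq(1+\varepsilon)\Leb(C)$. Hence
\begin{equation}\label{chain}
h_{(2)}(M)=\E\sum_{\alpha\in\mathcal A}p_\alpha(M)\leq\E\,\#(C\cap\Z^n)\leq\E\,\#(C'\cap\Z^n)\leq(1+\varepsilon)v .
\end{equation}
As $b$ is arbitrary, $h_{(2)}(M)\leq v$.

Assume now that $h_{(2)}(M)=v$. Then \eqref{chain} gives
\begin{equation}\label{defect}
\E\,\#(C\cap\Z^n)\geq v,\qquad \E\sum_{\alpha\in C'\cap\Z^n}d_\alpha(M)^2\leq\varepsilon v .
\end{equation}
Fix $k\geq1$. The exponents $k\alpha+\beta$, with $\alpha\in C\cap\Z^n$ and $\beta\in\{0,\dots,k-1\}^n$, are pairwise distinct. Each is a sum of $k$ vectors of the form $\alpha+e$ with $e\in\{0,1\}^n$, and these vectors lie in $C'$. By lemma \ref{product}(i),
\[
p_{k\alpha+\beta}(kM)\geq1-k^2\sum_{e\in\{0,1\}^n}d_{\alpha+e}(M)^2 .
\]
Sum over $\alpha$ and $\beta$, and take expectations. Lemma \ref{count} and \eqref{defect} give
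\[
h_{(2)}(kM)\geq k^nv-2^nk^{n+2}\varepsilon v .
\]
The left side does not depend on $b$. Letting $b$ tend to infinity, we obtain $h_{(2)}(kM)\geq k^nv$.
\end{proof}

\section{Proof of corollary \ref{cor}}\label{seccor}

By theorem \ref{main}, the integer $P_2$ is positive and smaller than $2^n\vol(X)/n!$. So $\vol(X)>n!/2^n$, and $P_{m+1}\geq m^n\vol(X)/n!>(m/2)^n$. This is (i).

Varieties of general type of given dimension and bounded volume form a birationally bounded family \cite{HM,Tak06}. If $P_2\leq c$, then $\vol(X)\leq c\cdot n!$, which proves the second assertion of (ii). If $P_4\leq c$, then $P_2\leq c$ as well, and $(3/2)^n<c$ by (i). So the dimension is bounded too, and the first assertion follows. \qed

\begin{remark}
The factor $1/n!$ in theorem \ref{main} cannot be replaced, on either side, by a better constant independent of $m$, since $n!\,P_m/m^n$ tends to $\vol(X)$. As for the case left open, a variety as in theorem \ref{main} with $P_2=1$ would have to satisfy $n!/2^n<\vol(X)\leq n!$. We do not know whether one exists.
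\end{remark}

\end{document}
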